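\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\dg}{\dagger}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Hol}{\mathrm{Hol}}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}

\title{Sharp asymptotics of Ising correlators on critical planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotics of order-disorder correlators of the critical Ising model on any doubly periodic planar graph. Up to one constant per insertion, the square of a correlator is a Coulomb gas sum. The error is of order $\ell^{-2}$, where $\ell$ is the smallest distance between insertions, and this order is optimal. The formula also holds on all flat s-embeddings, periodic or not, with an error of order $\log\ell/\ell$.
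\end{abstract}

\section{Introduction}

On the square lattice at the critical temperature, the correlation of two Ising spins at distance $r$ is asymptotic to a constant multiple of $r^{-1/4}$ (\cite{MW}). Universality predicts the same law on every critical doubly periodic planar graph, once the graph is suitably drawn. For a correlator of several order and disorder variables (\cite{KC}), field theory predicts that the square is a neutral Coulomb gas sum (\cite{DSZ}).

On the square lattice, this was derived by Dub\'edat (\cite[Theorem 4]{Dub_bos}) from an exact bosonization identity and the asymptotics of monomer correlators (\cite{Dub_CR}). There the insertions are at comparable distances from each other, and no rate is given. Chelkak, Hongler and Izyurov treated planar domains (\cite{CHI,CHI_mixed}), and Chelkak, Izyurov and Mahfouf extended the results on spins to isoradial graphs (\cite{CIM}). These works use explicit discrete holomorphic functions which are special to the isoradial setting.

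On a general doubly periodic graph, the critical point was located in \cite{Li,CDC}, and the right way to draw the graph is Chelkak's s-embedding (\cite{Che}). Mahfouf (\cite{Mah}) recently proved that spin correlations on such graphs have a conformally covariant scaling limit. His normalizing factor is identified only up to $\delta^{o(1)}$, where $\delta$ is the mesh, and the sharp asymptotics of the full-plane two-point function are left open.

We obtain these asymptotics here. On every critical doubly periodic graph there are a periodic function $\mc C>0$ and a periodic displacement $v\mapsto z(v)$ of the vertices of the s-embedding such that
$$\E(\sigma(v)\sigma(v'))=\frac{\mc C(v)\,\mc C(v')}{|z(v)-z(v')|^{1/4}}\left(1+O(|v-v'|^{-2})\right).$$
The error term cannot be improved. Our main result, Theorem \ref{Thm:main}, is the corresponding statement for any number of order and disorder variables, with no assumption that their mutual distances are comparable. With a weaker error term, it holds on all flat s-embeddings. This class contains the isoradial graphs and the circle patterns of \cite{Lis} with bounded geometry, and requires no periodicity.

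In Sect.~2, certain cross-ratios of correlators are written as determinants in which the lattice constants cancel. Discrete holomorphic spinors are studied in Sect.~3, starting from an energy inequality. The determinants are evaluated asymptotically in Sect.~4, which ends with the theorem. Sect.~5 compares the argument with earlier ones and lists what remains open.

\section{Determinantal identities}

\subsection{Graphs and embeddings}

Let $\Gamma$ be an infinite planar graph with dual $\Gamma^\dg$, both locally finite and without loops. Each edge $e$ of $\Gamma$ carries a coupling $J_e>0$, and we write $e^{-2J_e}=\tan(\theta_e/2)$. Spins $\sigma(v)$ sit on $\Gamma$ and disorders $\mu(f)$ on $\Gamma^\dg$; a pair of disorders negates the couplings across a path joining them. The expectation $\E$ refers to the infinite volume limit with free boundary conditions.

A {\em site} is a vertex $v\in\Gamma$ or a face $f\in\Gamma^\dg$. A {\em corner} is a pair $c=(vf)$ of adjacent sites. The corners cut the plane into {\em quads}, one for each edge $e$. The medial graph has the quads as vertices and the corners as edges. We orient $c$ from a quad $e_-(c)$ to a quad $e_+(c)$, with $v$ on the right. Each quad then has two incoming and two outgoing corners, and the corners at a site form a directed cycle.

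Define a matrix $U$ indexed by corners as follows. The entry $U(c',c)$ vanishes unless $e_+(c)=e_-(c')=e$. In that case it is $\pm\cos\theta_e$ if $c,c'$ share a face, and $\pm\sin\theta_e$ if they share a vertex. The signs are chosen so that $U$ is orthogonal and their product around each site is $-1$. Then
$$K=I-U$$
is a Kasteleyn matrix of the bipartite graph of \cite{Dub_bos}, and $KX=0$ is the propagation equation for fermions.

An {\em s-embedding} (\cite{Che}) consists of a complex solution of $K\mc X=0$ and of positions of the sites in $\C$, such that $f-v=\mc X(c)^2$ for each corner $c=(vf)$ and the quads tile the plane. There is then a real function $\mc Q$ on sites with $\mc Q(f)-\mc Q(v)=|\mc X(c)|^2$. The embedding is {\em flat} if the sides of the quads are bounded above and below, their angles are bounded below, and $\mc Q$ is bounded. These are the assumptions {\sc Unif} and {\sc Flat} of \cite{Che}; they keep $\theta_e$ away from $0$ and $\pi/2$. We use two results of that paper.
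\begin{itemize}
\item Every critical doubly periodic Ising model has a doubly periodic flat s-embedding (\cite[Lemma 2.3]{Che}, based on \cite{KLRR}).
\item On a flat s-embedding, a large square annulus of aspect ratio $3$ contains a dual circuit of the random cluster model with probability bounded below, for all boundary conditions (\cite[Corollary 1.4]{Che}). Hence $\E(\sigma(v)\sigma(v'))\to0$ as $v'\to\infty$.
\end{itemize}

We treat two cases together. In the {\em flat case}, the embedding is flat, $\eps(r)=\log r/r$, and $z(u)$ denotes an arbitrary point within bounded distance of the site $u$. In the {\em periodic case}, the embedding is flat and doubly periodic, $\eps(r)=r^{-2}$, and $z(u)$ is a specific point constructed in Sect.~\ref{ss:branch}. Implied constants depend only on the bounds above (in the periodic case, on the model) and on the number of insertions. All scales $r,R,\ell,L$ are assumed large enough.

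\subsection{Bosonization}

A set $\varpi=\{u_1,\dots,u_N\}$ of sites is {\em even} if it consists of $2m$ vertices and $2n$ faces. It is {\em pure} if moreover $m=0$ or $n=0$. With $z_j=z(u_j)$, set
\begin{align*}
\tau(\varpi)&=\E\Big(\prod_{v\in\varpi\cap\Gamma}\sigma(v)\prod_{f\in\varpi\cap\Gamma^\dg}\mu(f)\Big)^2,\\
T(\varpi)&=(-1)^n\,2^{-N/2}\sum_{\substack{\nu\in\{\pm1\}^N\\ \sum\nu_j=0}}\ \prod_{j:\,u_j\in\Gamma^\dg}\nu_j\ \prod_{j<k}|z_j-z_k|^{\nu_j\nu_k/2}.
\end{align*}
Let $T_+(\varpi)$ be the same expression with each term replaced by its absolute value. For pure sets, $T=T_+$ and $\tau>0$.

The only asymptotic formula that we take from the literature is the following (\cite[Theorem 1.2 and (1.6)]{CHI}, \cite[Theorem 4]{Dub_bos}). On the critical square lattice there is $C_0>0$ such that
\begin{equation}\label{eq:square}
\tau(\varpi)=C_0^N\,\big(T(\varpi)+o(T_+(\varpi))\big)
\end{equation}
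when $\varpi$ is a pure set of vertices which approximates larger and larger dilates of a fixed configuration. By duality, the same holds for faces.

For a finite set $\gamma$ of corners, let $\partial\gamma$ be the set of sites that belong to an odd number of them. Every even set is of the form $\varpi=\partial\gamma$ for some {\em cut} $\gamma$. Let $K_\varpi=I-\Sigma U$, where $\Sigma$ is diagonal, equal to $-1$ on $\gamma$ and to $1$ elsewhere. Another cut gives a conjugate matrix. On a finite planar graph, the bosonization identity for squares (\cite[Lemma 3]{Dub_bos}) and Kasteleyn's theorem give
$$\tau(\varpi)=\det K_\varpi/\det K$$
(see also \cite{BdT}, and \cite{CCK} for the Pfaffian form). Write $G_\varpi=K_\varpi^{-1}$ and $G=G_\emptyset$. Since $U$ is orthogonal, $2G_\varpi-I$ is antisymmetric. Flipping the signs of the rows of $\Sigma U$ in a set $\gamma'$ is a finite rank perturbation, so that
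\begin{equation}\label{eq:minor}
\tau(\varpi\triangle\partial\gamma')=\tau(\varpi)\det(2G_\varpi-I)_{\gamma'},
\end{equation}
where the last factor is a principal minor. In particular, for distinct corners $c=(vf)$ and $c'=(v'f')$,
$$4G(c,c')^2=\tau(\partial\{c,c'\})\leq\E(\sigma(v)\sigma(v'))^2,$$
because disorders only change signs in the high temperature expansion.

Now exhaust $\Gamma$ by finite graphs and pass to a subsequential limit. We obtain a matrix $G$ with $KG=GK=I$, whose entries tend to $0$ when one argument goes to infinity, and such that $\tau(\varpi)=\det(I+(K_\varpi-K)G)$. For pure $\varpi$, the resolvent formula gives an inverse $G_\varpi$ of $K_\varpi$ with the same decay, and \eqref{eq:minor} still holds.

We say that $X$ {\em decays} if its $\ell^2$ norms on dyadic annuli are bounded. In that case
\begin{equation}\label{eq:unique}
X=G_\varpi(K_\varpi X)\quad\text{whenever $K_\varpi X$ has finite support.}
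\end{equation}
Indeed, if $\chi$ is a cutoff at scale $r$, then $[K_\varpi,\chi]X$ lives on an annulus of scale $r$ and has bounded $\ell^1$ norm. Its image under $G_\varpi$ therefore tends to $0$ pointwise.

\subsection{Cross-ratios}

Let $\varpi_0,\varpi_1,\varpi_2$ be pure, with matrices $K_a$ and inverses $G_a$, and let $V_a=K_a-K_0$. Assume that $\eta$ is a finitely supported function which equals $1$ on the rows and columns where $V_1$ is nonzero, and $0$ on those where $V_2$ is nonzero. Then $K_0+V_1+V_2$ is the matrix of $\varpi_3=\varpi_0\triangle\varpi_1\triangle\varpi_2$.

Put $\Theta_a=(I+V_aG_0)^{-1}V_a$, so that $G_a-G_0=-G_0\Theta_aG_0$. Then
$$\frac{\tau(\varpi_0)\tau(\varpi_3)}{\tau(\varpi_1)\tau(\varpi_2)}=\frac{\det(I+V_1G_2)}{\det(I+V_1G_0)}=\det(I-\Theta_1G_0\Theta_2G_0).$$
From $G_0[K_0,\eta]G_0=\eta G_0-G_0\eta$ we get
$$\Theta_1G_0[K_0,\eta]G_0\Theta_2=\Theta_1G_0\Theta_2,\qquad \Theta_2G_0[K_0,\eta]G_0\Theta_1=-\Theta_2G_0\Theta_1.$$
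Using $\det(I+AB)=\det(I+BA)$, we arrive at:

\begin{Lem}[Cross-ratio identity]\label{Lem:cross}
With $P_a=(G_a-G_0)[K_0,\eta]$,
$$\frac{\tau(\varpi_0)\tau(\varpi_3)}{\tau(\varpi_1)\tau(\varpi_2)}=\det(I+P_1P_2).$$
\end{Lem}

The right-hand side involves the inverse matrices only where $\eta$ varies, which will be far from all insertions. No inverse is needed for $\varpi_3$.

\section{Discrete spinors}

In this section $\varpi$ is any finite set of pairwise non-adjacent sites, called branch points. A {\em spinor} (on corners, on quads, or on the plane) is a function with monodromy $-1$ around each branch point. In a local trivialization $K_\varpi$ coincides with $K$, and we write $K$ for both. Since $K^t=-U^tK$, the equations $KX=0$ and $K^tX=0$ are equivalent; a real spinor satisfying them is a {\em solution}.

\subsection{An energy inequality}

To a real spinor $W$ on corners, associate the complex spinor $F=F_W$ on quads defined by
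$$W(c)=\Re\big(\mc X(c)F(e_-(c))\big).$$
The two outgoing values of $\mc X$ at a quad are uniformly independent over $\R$. Indeed, an incoming value is a bounded combination of them, and its angle with either one is, modulo $\pi$ and up to sign, half an angle of the quad. So $|F(e)|$ is comparable to the size of $W$ on the outgoing corners of $e$. Set $dF(c)=F(e_+(c))-F(e_-(c))$ and $\mc E(W)=\|dF\|_2$. From $U^t\mc X=\mc X$ we get
\begin{equation}\label{eq:Kt}
K^tW(c)=-\Re(\mc X(c)\,dF(c)).
\end{equation}

{\bf Signed areas.} Let $W$ be finitely supported. Around a site $u$, list the quads $e_1,\dots,e_n$ counterclockwise, and let $c_k$ separate $e_k$ from $e_{k+1}$. Let $F_k$ be the values of $F$ continued along this list. Thus $F_{k+n}=\pm F_k$, with the minus sign exactly when $u\in\varpi$. Put
$$\mc A_u=\sum_{k=1}^n\Im(\bar F_kF_{k+1}).$$
Each corner contributes opposite terms at its two endpoints, so $\sum_u\mc A_u=0$.

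Write $\mc X(c_k)\in e^{i\phi_k}\R$, where $\phi_k-\phi_{k-1}$ is half the angle of $e_k$ at $u$; thus $\phi_n=\phi_0+\pi$. Suppose first that $K^tW$ vanishes at every $c_k$. By \eqref{eq:Kt}, the function equal to $h(\phi)=\Re(e^{i\phi}F_k)$ on $[\phi_{k-1},\phi_k]$ is continuous. It solves $h''=-h$ on each of these intervals, and integration by parts gives
$$\int_{\phi_0}^{\phi_0+\pi}(h'^2-h^2)\,d\phi=\sum_kh(\phi_k)\,\Im\big(e^{i\phi_k}(F_{k+1}-F_k)\big)=\mc A_u.$$
If $u\notin\varpi$, then $h(\phi+\pi)=-h(\phi)$. Wirtinger's inequality gives $\mc A_u\geq0$, with equality only if the $F_k$ are all equal. If $u\in\varpi$ and $W(c_0)=0$, then $h$ vanishes at both ends of the interval, and again $\mc A_u\geq0$.

In both cases $\mc A_u$ is a quadratic form in the increments $dF(c_k)$, and the possible local configurations form a compact family. Hence, for general $W$ and any $\delta>0$, with sums over the corners at $u$,
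\begin{align*}
\mc A_u&\geq C^{-1}\sum|dF|^2-C\sum|K^tW|^2&&(u\notin\varpi),\\
\mc A_u&\geq-\delta\sum|dF|^2-C_\delta\Big(\sum|K^tW|^2+W(c_0)^2\Big)&&(u\in\varpi).
\end{align*}
Mark one corner at each branch point. Every corner has an endpoint outside $\varpi$, so summing over $u$ with $\delta$ small yields
\begin{equation}\label{eq:energy}
\mc E(W)\lesssim\|K^tW\|_2\quad\text{if $W$ vanishes at the marked corners.}
\end{equation}

{\bf Solvability.} Suppose that the branch points are at mutual distances at least $\ell$ (take $\ell=\infty$ if there is only one). For $u\in\varpi$ and $r\geq1$,
\begin{equation}\label{eq:hardy}
\|W\|_{\ell^2(B(u,r))}\lesssim r\,(1+\log^+(r/\ell))\,\mc E(W).
\end{equation}
For $r\leq\ell/2$, use the Poincar\'e inequality for antiperiodic functions on an annulus around $u$, and then the ordinary one for $|F|$ on the disc. For larger $r$, note that the mean of $|F|$ on $B(u,r)$ changes by $O(\mc E(W))$ when $r$ doubles.

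Let $\|\mc R\|_*=\sup\langle W,\mc R\rangle/\mc E(W)$, the supremum being over finitely supported $W$. Restrict now to those $W$ that vanish at the marked corners. By \eqref{eq:energy}, the linear form $K^tW\mapsto\langle W,\mc R\rangle$ has norm $O(\|\mc R\|_*)$. The Riesz representation theorem gives:

\begin{Lem}[Solvability]\label{Lem:solve}
If $\varpi\neq\emptyset$ and $\|\mc R\|_*<\infty$, there is a spinor $X'$, linear in $\mc R$, such that $\|X'\|_2\lesssim\|\mc R\|_*$ and $KX'=\mc R$ except at the marked corners.
\end{Lem}

\subsection{Holomorphic approximation}

A {\em region of scale $r$} is a disc or a round annulus of fixed shape, dilated by $r$. On such a region $D$ we use the norms $\|X\|_D=r^{-1/2}\|X\|_{\ell^2(D)}$ and $\|g\|_D=r^{-1/2}\|g\|_{L^2(D)}$. Thus $z^{-1/2}$ has norm of order one on every dyadic annulus. Let $\Sol(D)$ and $\Hol(D)$ be the real Hilbert spaces of solutions and of holomorphic spinors on $D$.

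Fix concentric regions $D_1\Subset D_2\Subset D_3$ of scale $r$ which contain no branch point. Spinors on $D_3$ can be viewed as spinors for a single branch point, placed at the center or outside at distance $O(r)$, according to the monodromy. So the previous estimates apply. Cutoff functions are evaluated on quads and act on $W(c)$ through $e_-(c)$. Applying \eqref{eq:energy} to $\chi X$, for a cutoff $\chi$ and $X\in\Sol(D_3)$, we get
\begin{equation}\label{eq:cacc}
\|dF_X\|_{\ell^2(D_2)}\lesssim r^{-1}\|X\|_{\ell^2(D_3)}.
\end{equation}

{\bf First order.} View $F$ as a piecewise constant function on the plane. For a smooth spinor $\varphi$ vanishing near $\varpi$, let $\varphi_c$ be its mean on the segment $c$, and set $\iota_0\varphi(c)=\Re(\mc X(c)\varphi_c)$. If $W$ or $\varphi$ has bounded support, then by \eqref{eq:Kt}
$$\langle W,K\iota_0\varphi\rangle=-\frac12\Re\sum_{c=(vf)}dF(c)\Big(\int_v^f\varphi\,dz+\bar\varphi_c\,(\mc Q(f)-\mc Q(v))\Big).$$
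For any $1$-form $\omega$ we have $\sum_cdF(c)\int_v^f\omega=-\sum_eF(e)\oint_{\partial e}\omega$. The first term therefore contributes $-\Im\int F\bar\partial\varphi\,dA$. From the second term we may subtract the increment along $c$ of $\bar\varphi_u\mc Q(u)$, where $\varphi_u$ is the mean of $\varphi$ on the unit disc around $u$. Since $\mc Q$ is bounded, the trace and Poincar\'e inequalities give
\begin{equation}\label{eq:cons}
\Big|\langle W,K\iota_0\varphi\rangle+\Im\int F\bar\partial\varphi\,dA\Big|\lesssim\sum_c|dF(c)|\,\|\nabla\varphi\|_{L^2(B(c,C))}.
\end{equation}

Let $g\in\Hol(D_3)$, and let $\chi$ be a cutoff equal to $1$ near $D_2$. By \eqref{eq:hardy}, $\mc E(\chi W)\lesssim\mc E(W)$. So \eqref{eq:cons} gives $\|\chi K\iota_0g\|_*\lesssim r^{-1}\|g\|_{L^2(D_3)}$. By Lemma \ref{Lem:solve}, there is a solution on $D_2$ within $O(r^{-1}\|g\|_{D_3})$ of $\iota_0g$.

Conversely, let $X\in\Sol(D_3)$. For $\varphi\in C_c^\infty(D_2)$ we have $\|\nabla\varphi\|_2\asymp\|\bar\partial\varphi\|_2$. Hence \eqref{eq:cacc} and \eqref{eq:cons} give
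$$\Big|\int F_X\bar\partial\varphi\,dA\Big|\lesssim r^{-1}\|X\|_{\ell^2(D_3)}\|\bar\partial\varphi\|_2.$$
By duality, $F_X$ is within $O(r^{-1}\|X\|_{D_3})$ of its orthogonal projection $g$ on $\Hol(D_2)$. Thus $\|X-\iota_0g\|_{D_1}\lesssim r^{-1}\|X\|_{D_3}$.

In the flat case we set $\iota=\iota^\sharp=\iota_0$ and $p=1$.

{\bf Periodic correctors.} In the periodic case, choose $\mc X$, and hence $U$, periodic. Let $z_c$ be the midpoint of $c$. By \eqref{eq:cacc}, a periodic solution has finite energy, so its $F$ is constant. The periodic complex solutions are therefore spanned by $\mc X$ and $\bar{\mc X}$.

Let $\phi(c)=\xi z_c+\zeta\bar z_c$, and let $K(\xi,\zeta)=e^{-\phi}Ke^{\phi}=I-U(\xi,\zeta)$ act on periodic functions. Since $U$ is orthogonal, a Schur complement reduces the kernel of $K(\xi,\zeta)$, for small $(\xi,\zeta)$, to that of an analytic $2\times2$ matrix. The linear part of this matrix has entries $\sum_cX'(c)K(\phi X)(c)$, where $X,X'\in\{\mc X,\bar{\mc X}\}$ and the sum is over one period. A quad $e$ contributes $\oint_{\partial e}\phi\,dz$ and $\oint_{\partial e}\phi\,d\bar z$ on the diagonal, and $\oint_{\partial e}\phi\,d\mc Q$ off the diagonal. The last quantity sums to zero because $\mc Q$ is periodic. So the linear part is a nonzero multiple of $\mathrm{diag}(\zeta,-\xi)$.

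Consequently the curve $\det K(\xi,\zeta)=0$ has a node at the origin. By the implicit function theorem, one branch is $\zeta=\kappa(\xi)=O(\xi^2)$, and it carries an analytic null vector $\sum_n\mc X_n\xi^n$ with $\mc X_0=\mc X$. The curve is symmetric about the origin, since $U(-\xi,-\zeta)^t=U(\xi,\zeta)^{-1}$. Hence $\kappa$ is odd, and $\kappa(\xi)=\kappa_3\xi^3+O(\xi^5)$.

Give the monomial $\xi^n\bar z^m$ the weight $n-m$. The operator $e^{-\xi z}Ke^{\xi z}$ acts on series in these monomials, with periodic coefficients, without lowering weights. It annihilates $e^{\kappa(\xi)\bar z}\sum_n\mc X_n\xi^n$. We keep the terms of weight at most $3$ and replace $\xi^n$ by the $n$-th derivative of a holomorphic spinor $g$ at $z_c$:
$$\iota^\sharp g(c)=\Re\Big(\sum_{n=0}^3\mc X_n(c)g^{(n)}+\kappa_3\bar z_c\big(\mc X_0(c)g^{(3)}+\mc X_1(c)g^{(4)}\big)\Big),\qquad\iota g(c)=\Re\sum_{n=0}^2\mc X_n(c)g^{(n)}.$$
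By Taylor's formula, only terms of weight at least $4$ survive in $K\iota^\sharp g$:
\begin{equation}\label{eq:resid}
|K\iota^\sharp g(c)|\lesssim\sup_{B(c,C)}\big(|g^{(4)}|+|z|\,|g^{(5)}|\big).
\end{equation}
The map $\iota$ does not depend on the origin. If the origin is the center of $D_3$, then on $D_2$ the difference $\iota^\sharp g-\iota g$ has relative size $r^{-2}$, and $\iota g-\iota_0g$ has relative size $r^{-1}$. We set $p=3$.

By \eqref{eq:resid}, \eqref{eq:hardy} and Lemma \ref{Lem:solve}, there is a solution within relative distance $r^{-3}$ of $\iota^\sharp g$. Conversely, given a solution $X$, the first order estimate provides $g_1$ with $X=\iota^\sharp g_1+O(r^{-1})$. Subtracting from $X$ a solution which is $r^{-3}$-close to $\iota^\sharp g_1$ leaves a solution of size $O(r^{-1})$. Repeating this twice on intermediate regions gives $X=\iota^\sharp(g_1+g_2+g_3)+O(r^{-3})$.

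Finally, in both cases $F_{\iota^\sharp g}$ differs from $g$ by a term of relative size $r^{-1}$. This can be iterated on intermediate regions to bound $g$ in terms of $\iota^\sharp g$. We have proved:

\begin{Lem}[Approximation away from branch points]\label{Lem:bulk}
There are uniformly bounded linear maps $\mc I:\Hol(D_3)\to\Sol(D_2)$ and $\Pi:\Sol(D_3)\to\Hol(D_2)$ such that
$$\|\mc Ig-\iota^\sharp g\|_{D_2}\lesssim r^{-p}\|g\|_{D_3},\qquad\|X-\iota^\sharp\Pi X\|_{D_1}\lesssim r^{-p}\|X\|_{D_3}.$$
Moreover $\|g\|_{D_1}\lesssim\|\iota^\sharp g\|_{D_2}+r^{-3}\|g\|_{D_3}$. The same holds for $\iota$, with $\eps(r)$ in place of $r^{-p}$.
\end{Lem}

\subsection{Branch points}\label{ss:branch}

Consider a single branch point $u$ with marked corner $c$. Take $z(u)$ as the origin; in the periodic case, take $u$ itself until $z(u)$ is defined. We write $\|\cdot\|_r$ for the norm on an annulus of scale $r$ around the origin. A {\em solution with a defect} is a spinor with $KX=t\delta_c$ for some $t=t(X)$. We also set $s(X)=X(c)-t/2$. If $t=0$, then $X$ is a solution branching at $u$. If $s=0$, then $X(c)=-UX(c)$, so $X$ is a solution branching at the other endpoint of $c$.

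{\bf The flux.} Let $\eta$ be a smooth radial cutoff at scale $r$, equal to $1$ inside, and put
$$\mc B(X,X')=\sum_{c'}d\eta(c')X(c')X'(c').$$
Clearly $|\mc B(X,X')|\lesssim\|X\|_r\|X'\|_r$. Write the orthogonality of $U$ at each quad, multiply by $\eta$ and sum. For two solutions with defects this gives
\begin{equation}\label{eq:flux}
\mc B(X,X')=-s(X)t(X')-t(X)s(X').
\end{equation}
For holomorphic spinors on the annulus, the summation by parts that led to \eqref{eq:cons} gives
\begin{equation}\label{eq:flux2}
\mc B(\iota\varphi,\iota\psi)=-\frac12\Re\oint\varphi\psi\,dz+O\big(r^{-1}\|\varphi\|_r\|\psi\|_r\big).
\end{equation}

{\bf The discrete inverse square root.} Let $\chi_0$ vanish near the origin and equal $1$ outside a fixed disc. For $a\in\C$, the spinor $\varphi=a\chi_0z^{-1/2}$ has a square integrable gradient, so $\|K\iota_0\varphi\|_*\lesssim|a|$ by \eqref{eq:cons} and \eqref{eq:hardy}. Lemma \ref{Lem:solve} provides a solution with a defect $Y_a$ on the whole plane. It is $\R$-linear in $a$, and $\|Y_a-\iota_0\varphi\|_2\lesssim|a|$. Letting $r\to\infty$ in \eqref{eq:flux2}, we find
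$$\mc B(Y_a,Y_b)=\pi\Im(ab),\qquad\text{hence}\qquad s(Y_a)\,t(Y_a)=-\pi\,\Re a\,\Im a.$$
The linear forms $s(Y_a)$ and $t(Y_a)$ are bounded. So there are $\lambda\in\{1,i\}$ and real numbers $\alpha_c,\beta_c$, with absolute values bounded above and below, such that
\begin{equation}\label{eq:st}
s(Y_a)=\alpha_c\Re(a/\lambda),\qquad t(Y_a)=\beta_c\Im(a/\lambda).
\end{equation}
Thus $Y_\lambda$ is a solution branching at $u$, and $Y_{i\lambda}$ is a solution branching at the other endpoint of $c$. Two solutions branching at the same site have zero flux, so their leading coefficients cannot lie one in $\R^*$ and the other in $i\R^*$. It follows that $\lambda=\lambda(u)$ does not depend on $c$. By connectedness, it takes one value on $\Gamma$ and the other on $\Gamma^\dg$.

{\bf Behavior at infinity.} Let $\varphi$ be $az^{-1/2}$ or $az^{1/2}$, with $|a|=1$. Let $X$ be a solution outside a fixed disc, with $X-\iota^\sharp\varphi$ bounded in $\ell^2$ there. By Lemma \ref{Lem:bulk}, on a wide annulus of scale $2^k$ we have $X=\iota^\sharp g_k+O(e_k)$, where $e_k=2^{-pk}\|\varphi\|_{2^k}$. Moreover $g_{k+1}-g_k=O(e_k)$ on a neighborhood of $\{2^k\leq|z|\leq2^{k+1}\}$.

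Split the Laurent series as $g_k=g_k^++g_k^-$, with exponents $\geq-1/2$ and $\leq-3/2$ respectively. By the maximum principle for $z^{1/2}g_k^+$, we have $g_k^+\to\varphi$, and the increments of $g_k^+$ are $O(e_k)$ at all scales below $2^k$. Hence, at scale $r=2^j$,
\begin{equation}\label{eq:cousin}
X=\iota^\sharp\Big(\varphi+g_{k_0}^-+\sum_{k_0\leq k<j}(g_{k+1}^--g_k^-)\Big)+O\Big(\sum_{k\geq j}e_k\Big),
\end{equation}
where $k_0$ is fixed. At this scale, the $k$-th term of the inner sum has norm $O(e_k2^k/r)$. It has norm $O(e_k4^k/r^2)$ once its $z^{-3/2}$ term is removed.

For $X=Y_a$, we obtain in both cases
\begin{equation}\label{eq:Y1}
\|Y_a-\iota(az^{-1/2})\|_r\lesssim|a|\log r/r.
\end{equation}
In the periodic case $e_k\asymp8^{-k}$. The coefficients of $z^{-3/2}$ in \eqref{eq:cousin} then converge, and $Y_\lambda=\iota(\lambda z^{-1/2}+b'z^{-3/2})+O(r^{-2})$ for some $b'\in\C$. We define
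$$z(u)=u+2b'/\lambda,$$
making the same choices at all translates of $u$, and we move the origin to $z(u)$. Then \eqref{eq:Y1} still holds, and in both cases
\begin{equation}\label{eq:Y2}
\|Y_\lambda-\iota(\lambda z^{-1/2})\|_r\lesssim\eps(r).
\end{equation}

Now let $g=az^{-1/2}+\psi$ be a holomorphic spinor on $0<|z|<R$, with $|g|\leq|z|^{-1/2}$ and $\psi=O(|z|^{1/2})$. By the Schwarz lemma, $|\psi|\lesssim R^{-1}|z|^{1/2}$. Let $X$ be any solution with a defect. By \eqref{eq:flux2} and \eqref{eq:Y1}, for $|b|=1$,
$$\mc B(X,Y_b)=\pi\Im(ab)+O(\|X-\iota g\|_R+\log R/R).$$
Comparing with $\mc B(Y_a,Y_b)$ through \eqref{eq:flux}, we get
\begin{equation}\label{eq:read}
(s(X),t(X))=(s(Y_a),t(Y_a))+O(\|X-\iota g\|_R+\log R/R).
\end{equation}
Similarly, pairing with $Y_\lambda$ gives $|t(X)|\lesssim\|X\|_R$.

{\bf The regular part.} We show that $\iota\psi$ is within $O(\eps(R))$, at scale $R$, of a solution in $B(0,R/2)$ without defect. Let $\chi$ be a cutoff equal to $1$ near $B(0,R/2)$ and supported in $B(0,3R/4)$.

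In the flat case, $\|\nabla(\chi_0\psi)\|_{L^2(B(0,0.9R))}\lesssim R^{-1/2}$. So $\|\chi K\iota_0(\chi_0\psi)\|_*\lesssim R^{-1/2}$ by \eqref{eq:cons} and \eqref{eq:hardy}. Lemma \ref{Lem:solve} gives a solution with a defect $X$ such that $\|X-\iota\psi\|_R\lesssim R^{-1}$. By \eqref{eq:read}, $t(X)=O(\log R/R)$. We remove this defect by subtracting a multiple of $Y_{i\lambda}$.

In the periodic case, write $\psi=bz^{1/2}+\psi_2$, with $|b|\lesssim R^{-1}$ and $|\psi_2|\lesssim R^{-2}|z|^{3/2}$. By \eqref{eq:resid}, the spinor $\mc R=\chi K(\chi_0\iota^\sharp\psi_2)$ is $O(R^{-2}(1+|z|)^{-5/2})$. Summing \eqref{eq:hardy} over dyadic scales gives $\|\mc R\|_*\lesssim R^{-2}$. The correction from Lemma \ref{Lem:solve} and its defect are both $O(R^{-2})$, and we remove the defect as before.

It remains to treat $\psi_1=bz^{1/2}$, and by linearity we may take $|b|=1$. Here $K(\chi_0\iota^\sharp\psi_1)=O((1+|z|)^{-7/2})$. Lemma \ref{Lem:solve} gives a solution with a defect $Z$ on the whole plane, with $Z-\chi_0\iota^\sharp\psi_1\in\ell^2$. Now \eqref{eq:cousin} applies with $e_k\asymp4^{-k}$ and gives
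$$\|Z-\iota\psi_1\|_r\lesssim r^{-1}.$$
This is the required accuracy, since $\|\psi_1\|_r\asymp r$. We claim that $t(Z)=0$.

By \eqref{eq:flux} and \eqref{eq:Y2}, it suffices to show that $\mc B(\iota\varphi,\iota\psi_1)\to0$ as $r\to\infty$, where $\varphi=\lambda z^{-1/2}$. Up to $O(r^{-2})$, the product $2\,\iota\varphi\cdot\iota\psi_1$ is the real part of
$$\mc X^2\varphi\psi_1+\mc X\mc X_1(\varphi\psi_1)'+|\mc X|^2\varphi\bar\psi_1+\mc X_1\bar{\mc X}\varphi'\bar\psi_1+\mc X\bar{\mc X}_1\varphi\overline{\psi_1'}.$$
The product $\varphi\psi_1$ is constant. So the second term vanishes, and the first one sums to zero against $d\eta$. In the third term we sum by parts as in \eqref{eq:cons}. This replaces it, up to $O(r^{-2})$, by a linear form in $\nabla(\varphi\bar\psi_1)$ with periodic coefficients. The functions $\nabla(\varphi\bar\psi_1)$, $\varphi'\bar\psi_1$ and $\varphi\overline{\psi_1'}$ are homogeneous of degree $-1$ and even under $z\mapsto-z$, while $\nabla\eta$ is odd. What remains is therefore a Riemann sum which converges to the integral of an odd function. This proves the claim.

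Adding $Y_a$ to the approximation of $\psi$, we conclude:

\begin{Lem}[Approximation at a branch point]\label{Lem:branch}
Let $g=az^{-1/2}+O(|z|^{1/2})$ be a holomorphic spinor on $0<|z|<R$, with origin at $z(u)$ and $|g|\leq|z|^{-1/2}$.
\begin{enumerate}
\item In $B(0,R/2)$ there is a solution with a defect such that $\|X-\iota g\|_R\lesssim\log R/R$.
\item If $a\in\lambda(u)\R$, there is one without defect such that $\|X-\iota g\|_R\lesssim\eps(R)$.
\item Every solution with a defect satisfies \eqref{eq:read} and $|t(X)|\lesssim\|X\|_R$.
\end{enumerate}
\end{Lem}

\section{Asymptotic analysis}

\subsection{Continuous spinors}

Let $\varpi=\{u_1,\dots,u_N\}$ be pure and nonempty, and let $\lambda$ be the common value of the $\lambda(u_j)$. Put $\omega(z)=\prod_j(z-z_j)$ and $d(z)=\min_j|z-z_j|$. For a spinor $\Phi$, let $a_j$ be the coefficient of $(z-z_j)^{-1/2}$ at $z_j$. We need bounds which are uniform in the positions of the $z_j$.

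Let $\mc V$ be the space of spinors $q/\sqrt\omega$, where $q$ is a polynomial of degree less than $N/2$. Through $a_j=q(z_j)/\sqrt{\omega'(z_j)}$, we view $\mc V$ as a subspace of $\C^N$ of dimension $N/2$. For $\Phi\in\mc V$ we have $\Phi^2=\sum_ja_j^2/(z-z_j)$, hence
$$|\Phi|\leq|a|\,d^{-1/2}\qquad\text{and}\qquad\sum_ja_j^2=0.$$
The second relation shows that $\bar{\mc V}$ is the Hermitian orthogonal complement of $\mc V$. So the orthogonal projection on $\mc V$ is $(I+i\mathsf A)/2$, with $\mathsf A$ real, antisymmetric and orthogonal. Thus
\begin{equation}\label{eq:graph}
\mc V=\{a:\ \Re(a/\lambda)=-\mathsf A\,\Im(a/\lambda)\}.
\end{equation}

Let $\mathsf B$ be the $N\times N/2$ matrix with entries $z_j^k/\sqrt{\omega'(z_j)}$, $0\leq k<N/2$. For a set $H$ of $N/2$ rows, $|\det\mathsf B_H|^2=\prod_{j\in H,k\notin H}|z_j-z_k|^{-1}$. This is proportional to $\prod_{j<k}|z_j-z_k|^{\nu_j\nu_k/2}$, where $\nu=-1$ exactly on $H$. Let $S$ be a set of $2n$ indices, and let $\Sigma_S$ be the diagonal matrix equal to $-1$ on $S$ and to $1$ elsewhere. We have $\det(\mathsf B^*\Sigma_S\mathsf B)/\det(\mathsf B^*\mathsf B)=\det(-i\mathsf A)_S$. The Cauchy--Binet formula then gives
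\begin{equation}\label{eq:CB}
\det\mathsf A_S=T(\varpi^S)/T(\varpi),
\end{equation}
where $\varpi^S$ has the same positions as $\varpi$, with the types (vertex or face) exchanged in $S$.

Next let $y\notin\{z_j\}$ and $b\in\C$. By \eqref{eq:graph}, we can subtract a unique element of $\mc V$ from $b\sqrt{\omega(y)}/((z-y)\sqrt{\omega(z)})$ so that all the $a_j$ lie in $\lambda\R$. Call the result $\Phi_{y,b}$. It is $\R$-linear in $b$ and is $O(1/z)$ at infinity, so that
$$\Phi_{y,b}^2=\frac{b^2}{(z-y)^2}+\sum_ja_j^2\Big(\frac1{z-z_j}-\frac1{z-y}\Big).$$
Take $|b|=1$ and let $A=\sum_ja_j^2$. The $a_j^2$ are real and of one sign, so $|A|=\sum_j|a_j|^2$. Suppose that $|A|\geq10/d(y)$. On the circle $|z-y|=2/|A|$, the function $(z-y)^2\Phi_{y,b}^2$ differs from $b^2-A(z-y)$ by at most $1/2$. By Rouch\'e's theorem it has exactly one zero inside, which is impossible for a square. Hence $|A|<10/d(y)$, and
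\begin{equation}\label{eq:pole}
|\Phi_{y,b}(z)|\lesssim|b|\Big(|z-y|^{-1}+d(y)^{-1/2}\big(|z-y|^{-1/2}+d(z)^{-1/2}\big)\Big).
\end{equation}

\subsection{Gluing}

A {\em frame} of scale $L\geq\ell$ is a family of at most $N$ disjoint discs $B(w_i,L)$. For $1\leq k\leq21$, set
$$\Delta_k=\bigcup_i\Big\{z:\ \big|\,|z-w_i|-\tfrac23L\,\big|<kL/200\Big\}.$$
Let $\eta$ be a smooth cutoff at scale $L$, equal to $1$ near the $w_i$ and to $0$ near infinity, with gradient supported in $\Delta_1$. A site is {\em inner} if its position is within $L/2$ of some $w_i$, and {\em outer} if it is at distance at least $0.85L$ from all of them. A pure set $\varpi$ of at most $N$ sites is {\em adapted} if:
\begin{itemize}
\item its positions are at mutual distances at least $\ell$;
\item each of its sites is inner or outer;
\item each $w_i$ is within $2L$ of one of its positions.
\end{itemize}
In that case $d\asymp L$ on $\Delta_{21}$. For $g\in\Hol(\Delta_5)$ with $\|g\|_{\Delta_5}\leq1$, define
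$$\Phi_g=\frac1\pi\int\Phi_{y,\,g(y)\bar\partial\eta(y)}\,dA(y).$$
Then $\bar\partial\Phi_g=g\bar\partial\eta$, all the coefficients $a_j$ lie in $\lambda\R$, and $\Phi_g=O(1/z)$ at infinity. Integrating \eqref{eq:pole} gives $|\Phi_g|\lesssim d^{-1/2}$.

We now construct discrete counterparts of $\Phi$ in two situations.
\begin{itemize}
\item[(A)] $\Phi\in\mc V$ and $|a|\lesssim1$. We set $g=0$, $X=0$ and $\eps'(r)=\log r/r$. Here the frame may be omitted.
\item[(B)] $\Phi=\Phi_g$, and $X\in\Sol(\Delta_4)$ is given with $\|X-\iota g\|_{\Delta_4}\lesssim\eps(L)$. We set $\eps'=\eps$.
\end{itemize}
Cover the plane, with bounded overlap, by patches $Q$ of three kinds: the discs $B(z_j,\ell/200)$, the set $\Delta_3$, and discs whose radius is a small multiple of the value of $d$ at their center. Let $r_Q\gtrsim\ell$ be the scale of $Q$. Overlapping patches have comparable scales, and there are $O(1)$ patches at each dyadic scale. Take a subordinate partition of unity with $|\nabla\chi_Q|\lesssim1/r_Q$. We may arrange that the patches of the first two kinds are the only ones meeting $B(z_j,\ell/400)$ and $\Delta_2$ respectively.

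On a patch of the first kind, let $X_Q$ be given by Lemma \ref{Lem:branch}, without defect in case (B). On the second kind, let $X_Q=\eta X+\mc I(\Phi-\eta g)$. On the third kind, let $X_Q=\mc I\Phi$. On overlaps we have $\|X_Q-\iota\Phi\|\lesssim\eps'(r_Q)$. The spinor $\Psi=\sum_Q\chi_QX_Q$ decays. Since $\sum_Q[K,\chi_Q]=0$, away from the marked corners $c_1,\dots,c_N$ it satisfies
$$K\Psi=[K,\eta]X+\mc R,\qquad\mc R=\sum_Q[K,\chi_Q](X_Q-\iota\Phi).$$
The $Q$-th term of $\mc R$ has $\ell^2$ norm $O(r_Q^{-1/2}\eps'(r_Q))$. By \eqref{eq:hardy},
$$\|\mc R\|_*\lesssim\sum_Qr_Q^{1/2}\eps'(r_Q)\,(1+\log^+(r_Q/\ell))\lesssim\ell^{1/2}\eps'(\ell).$$
Let $X'$ be given by Lemma \ref{Lem:solve}. Its norm on any region of scale $\gtrsim\ell$ is $O(\eps'(\ell))$. By \eqref{eq:unique},
\begin{equation}\label{eq:glue}
\Psi-X'=G_\varpi[K,\eta]X+\sum_jt_jG_\varpi(\cdot,c_j),
\end{equation}
where $t_j$ is the defect of $\Psi-X'$ at $c_j$.

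Consider case (A). By \eqref{eq:read} and \eqref{eq:st}, the data of $\Psi-X'$ at $c_j$ are
$$s_j=\alpha_{c_j}\Re(a_j/\lambda)+o(1),\qquad t_j=\beta_{c_j}\Im(a_j/\lambda)+o(1)\qquad(\ell\to\infty).$$
Let $\Im(a/\lambda)$ run through the standard basis of $\R^N$. The resulting matrix of defects has a bounded inverse, so \eqref{eq:glue} gives $\|G_\varpi(\cdot,c_j)\|_{\Delta_{20}}\lesssim1$. Also $2s_j=\sum_k(2G_\varpi-I)(c_j,c_k)t_k$, and so by \eqref{eq:graph}
\begin{equation}\label{eq:corner}
(2G_\varpi-I)(c_j,c_k)=-2\alpha_{c_j}\mathsf A_{jk}/\beta_{c_k}+o(1).
\end{equation}

Consider case (B). The $t_j$ now come only from $X'$, which is a solution with a defect near each $z_j$. By Lemma \ref{Lem:branch}, $|t_j|\lesssim\eps(\ell)$. Hence $G_\varpi[K,\eta]X=\Psi+O(\eps(\ell))$ on $\Delta_{20}$. In other words:

\begin{Lem}[Inverse matrices]\label{Lem:green}
In situation (B), up to an error of norm $O(\eps(\ell))$, the spinor $G_\varpi[K,\eta]X$ equals $\eta X+\iota(\Phi_g-\eta g)$ on $\Delta_4$, and $\iota\Phi_g$ on $\Delta_{20}\setminus\Delta_2$.
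\end{Lem}

We record a first consequence. Let $\varpi$ consist of vertices, and let $\varpi^S$ be obtained by moving $u_j$, $j\in S$, to the other endpoint of $c_j$. By \eqref{eq:minor}, \eqref{eq:CB} and \eqref{eq:corner},
$$\frac{\tau(\varpi^S)}{\tau(\varpi)}=\prod_{j\in S}\Big(-\frac{2\alpha_{c_j}}{\beta_{c_j}}\Big)\,\frac{T(\varpi^S)}{T(\varpi)}+o(1).$$
On the square lattice, apply this also with $\{u_j\}_{j\in S}$ in place of $\varpi$. Both sets are then pure, and \eqref{eq:square} shows that the product tends to $1$. Therefore \eqref{eq:square} holds for all even sets. This recovers \cite[Theorem 4]{Dub_bos}, with its constants.

\subsection{Limits of cross-ratios}

Let $\varpi_0,\varpi_1,\varpi_2$ be adapted to one frame. Assume that:
\begin{itemize}
\item $\varpi_0\triangle\varpi_1$ is inner, with an even number of sites in each disc;
\item $\varpi_0\triangle\varpi_2$ is outer;
\item the positions in $\varpi_3=\varpi_0\triangle\varpi_1\triangle\varpi_2$ are at mutual distances at least $\ell$.
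\end{itemize}
Join the sites of $\varpi_0\triangle\varpi_1$ by cuts on the inner side of $\Delta_{21}$, and those of $\varpi_0\triangle\varpi_2$ by cuts on the outer side. Then Lemma \ref{Lem:cross} applies, and the three notions of spinor are identified on $\Delta_{21}$.

The operators $P_a$ read their argument only on $\Delta_2$, and their values are solutions on $\Delta_{20}$. Their continuous analogues are $P_a^cg=\Phi_g^{\varpi_a}-\Phi_g^{\varpi_0}$, which map $\Hol(\Delta_5)$ boundedly to $\Hol(\Delta_{21})$. Subtracting two instances of Lemma \ref{Lem:green}, we get in situation (B)
$$\|P_aX-\iota P_a^cg\|_{\Delta_{20}}\lesssim\eps(\ell).$$
Taking $g=\Pi X$ shows that $P_a:\Sol(\Delta_6)\to\Sol(\Delta_{20})$ is uniformly bounded. Next take $X=\mc Ig$, with $\mc I:\Hol(\Delta_7)\to\Sol(\Delta_6)$. This gives $P_2\mc Ig=\mc IP_2^cg+O(\eps(\ell))$ in $\Sol(\Delta_6)$. With $P=P_1P_2$ and $P^c=P_1^cP_2^c$, it follows that
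\begin{equation}\label{eq:inter}
\|P\mc Ig-\iota P^cg\|_{\Delta_{20}}\lesssim\eps(\ell)\|g\|_{\Delta_7}.
\end{equation}

To compare determinants we need trace norms. For $k'<k$, the restriction $\Hol(\Delta_k)\to\Hol(\Delta_{k'})$ has bounded trace norm, as is seen in the Laurent basis. By Lemma \ref{Lem:bulk}, a restriction between spaces of solutions is $\mc I\Pi+O(L^{-1})$, and $\mc I\Pi$ factors through a restriction of holomorphic spinors. So a composition of two such restrictions is an operator of bounded trace norm, plus an operator of norm $O(L^{-2})$ and rank $O(L^2)$. Hence $\Sol(\Delta_{20})\to\Sol(\Delta_{12})$ has bounded trace norm, and so does $P:\Sol(\Delta_6)\to\Sol(\Delta_{12})$.

Let $\Pi:\Sol(\Delta_{12})\to\Hol(\Delta_{11})$. We have $\mc I\Pi X=X+O(\eps(\ell))$ on $\Delta_6$. So $P-P\mc I\Pi$ has trace norm $O(\eps(\ell))$ on $\Sol(\Delta_{12})$. On the other hand, by \eqref{eq:inter} and Lemma \ref{Lem:bulk}, $\Pi P\mc I-P^c$ has norm $O(\eps(\ell))$ from $\Hol(\Delta_7)$ to $\Hol(\Delta_9)$. So it has trace norm $O(\eps(\ell))$ on $\Hol(\Delta_7)$. The Fredholm determinant is Lipschitz on bounded sets of the trace class (\cite[Theorem 3.4]{Simon}), and $\det(I+P\mc I\Pi)=\det(I+\Pi P\mc I)$. Consequently
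\begin{equation}\label{eq:det}
\frac{\tau(\varpi_0)\tau(\varpi_3)}{\tau(\varpi_1)\tau(\varpi_2)}=\det(I+P^c)+O(\eps(\ell)).
\end{equation}

The determinant on the right depends only on continuous data: the positions, the values of $\lambda$, the frame, $\eta$ and the cuts. It is invariant under dilations. It is also invariant under the exchange of the two values of $\lambda$, which conjugates $P^c$ by multiplication by $i$. So we may compute it on the square lattice. Dilate the data by a factor tending to infinity, and choose sites of the same types within bounded distance of the dilated positions. The flat case of \eqref{eq:det} allows us to take these positions as the $z(u)$. Now apply \eqref{eq:square}. The constant $C_0$ and the dilation factor cancel, because $|\varpi_0|+|\varpi_3|=|\varpi_1|+|\varpi_2|$. We obtain:

\begin{Lem}[Cross-ratio asymptotics]\label{Lem:ratio}
Under the above assumptions,
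$$\frac{\tau(\varpi_0)\tau(\varpi_3)}{\tau(\varpi_1)\tau(\varpi_2)}=\frac{T(\varpi_0)T(\varpi_3)}{T(\varpi_1)T(\varpi_2)}+O(\eps(\ell)).$$
\end{Lem}

\subsection{Ising correlators}

For pure $\varpi$, put $\Lambda(\varpi)=\log(\tau(\varpi)/T(\varpi))$. Distances below are those between the positions $z(u)$.

{\bf Two insertions.} For three sites of the same type, set
$$\Lambda_u(u',u'')=\tfrac12\big(\Lambda(u,u')+\Lambda(u,u'')-\Lambda(u',u'')\big).$$
Suppose that their mutual distances lie in $[r/2,20r]$, and move $u'$ to a site $\tilde u'$ of the same type at distance at most $r/10$. Apply Lemma \ref{Lem:ratio} with the frame $B(z(u'),r/4)$ and
$$\varpi_0=\{u',u\},\qquad\varpi_1=\{\tilde u',u\},\qquad\varpi_2=\{u',u''\}.$$
The continuous cross-ratio is of order one, so $\Lambda_u$ changes by $O(\eps(r))$. The same holds if we move $u''$.

The triangles with a given vertex and with sides in $[r,10r]$ form a compact connected set. Any two of them are thus joined by $O(1)$ such moves. Hence $\Lambda_u$ is constant on these triangles up to $O(\eps(r))$. The ranges for $r$ and $2r$ overlap, and $\sum_{k\geq0}\eps(2^kr)\lesssim\eps(r)$. So there is $\mc C(u)>0$ such that
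$$\Lambda_u(u',u'')=2\log\mc C(u)+O(\eps(r))$$
on all these triangles. At a fixed scale $\Lambda$ is bounded, because the couplings are bounded above and below. Hence $\log\mc C$ is bounded. In the periodic case $\mc C$ is periodic, being a limit of translation invariant quantities. Finally, $\Lambda(u,u')=\Lambda_u(u',u'')+\Lambda_{u'}(u,u'')$. This proves, for $N=2$, the estimate
\begin{equation}\label{eq:pure}
\Lambda(\varpi)=2\sum_{u\in\varpi}\log\mc C(u)+O(\eps(\ell)),
\end{equation}
where $\ell$ is the smallest distance in $\varpi$.

{\bf Pure sets.} Let $N\geq4$, and let $u_1,u_2$ be a closest pair, at distance $\ell$. Let $L\geq\ell$ be the distance from this pair to the rest of $\varpi$, and let $w$ be the midpoint of $[z_1,z_2]$. By the parallelogram law, the other positions are at distance at least $\sqrt3L/2>0.85L$ from $w$. Apply Lemma \ref{Lem:ratio} with the frame $B(w,L)$ and
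$$\varpi_0=\varpi,\qquad\varpi_1=\varpi\setminus\{u_1,u_2\},\qquad\varpi_2=\{u_1,u_2\},\qquad\varpi_3=\emptyset.$$
The discrete cross-ratio is at least $1$ by Griffiths' inequality (for the dual model, in the case of faces). So we may take logarithms, which gives $\Lambda(\varpi)=\Lambda(\varpi_1)+\Lambda(\varpi_2)+O(\eps(\ell))$. By induction, \eqref{eq:pure} holds for all pure sets.

{\bf Mixed sets.} Let $\varpi$ be even, with both vertices and faces, and with smallest distance $\ell$. Let $\varpi_1$ be its set of faces. Let $\varpi_0$ consist of one vertex adjacent to each of these faces, and let $\varpi_2=\varpi_0\cup(\varpi\cap\Gamma)$. These three sets are pure, and $\varpi_3=\varpi$. They are adapted to the frame of discs of radius $\ell/2$ around the positions of $\varpi_1$, with $\ell/2$ in place of $\ell$. By Lemma \ref{Lem:ratio} and \eqref{eq:pure},
$$\tau(\varpi)=\prod_{u\in\varpi}\mc C(u)^2\,\big(1+O(\eps(\ell))\big)\Big(T(\varpi)+O(\eps(\ell))\frac{T(\varpi_1)T(\varpi_2)}{T(\varpi_0)}\Big).$$
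Moving positions by $O(1)$ changes each term of $T_+$ by a bounded factor. So the last fraction is comparable to $T_+(\varpi)$, which is at least $|T(\varpi)|$.

{\bf Optimality.} On the square lattice, Wu's formula for the diagonal correlation (\cite{MW}) has the expansion
$$\E\big(\sigma(0,0)\sigma(k,k)\big)=\mathrm{const}\cdot k^{-1/4}\Big(1-\frac1{64k^2}+O(k^{-4})\Big).$$
The two sites are translates of each other. Hence no periodic choice of $\mc C(u)$ and $z(u)-u$ can remove the second term.

We have proved:

\begin{Thm}\label{Thm:main}
Consider the Ising model on a flat s-embedding. There is a function $\mc C$ on vertices and faces, bounded away from $0$ and $\infty$, with the following property. For all $m,n\geq0$ there are $C,\ell_0$ such that, for every set $\varpi=\{v_1,\dots,v_{2m},f_1,\dots,f_{2n}\}$ of vertices and faces at mutual distances at least $\ell\geq\ell_0$,
$$\Bigg|\,\frac{\E\big(\prod_{i=1}^{2m}\sigma(v_i)\prod_{j=1}^{2n}\mu(f_j)\big)^2}{\prod_{u\in\varpi}\mc C(u)^2}-T(\varpi)\Bigg|\leq C\,\eps(\ell)\,T_+(\varpi).$$
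\begin{enumerate}
\item In general, this holds with $z(u)=u$ and $\eps(\ell)=\log\ell/\ell$.
\item For every critical doubly periodic Ising model, in its periodic s-embedding, it holds with $\mc C(u)$ and $z(u)-u$ periodic and with $\eps(\ell)=\ell^{-2}$. This order is optimal.
\end{enumerate}
\end{Thm}

For correlators of spins alone, or of disorders alone, the error is a relative one. A mixed sum $T(\varpi)$ may vanish, which is why the error is measured against $T_+(\varpi)$.

\section{Relations with other approaches}

\subsection{Logarithmic derivatives and loop ensembles}

In \cite{CHI,CIM}, spin correlations are recovered by summing their discrete logarithmic derivatives along a path. This requires an expansion of an explicit branching kernel to one order beyond the leading one. Here the kernel $Y_\lambda$ comes from Lemma \ref{Lem:solve}, and its leading order already gives the power law. The use of the flux \eqref{eq:flux} to read off values at a branch point follows the Cauchy formula of \cite{CIM}, itself a polarized form of Smirnov's integration of the square (\cite{Smi}).

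The argument of \cite{Mah} goes through the scaling limit of the random cluster loops; see \cite{CW} for this route on more general s-embeddings. The idea of identifying a universal limit by running the same argument on the square lattice appears in \cite{Mah}, where it is credited to Duminil-Copin. As explained there, the normalizing factor in bounded domains is governed by the full-plane two-point function. Theorem \ref{Thm:main} shows that this factor is a pure power of the mesh.

\subsection{Determinants and homogenization}

Determinants of Cauchy--Riemann operators with branch points are studied through boundary data in Palmer's work on $\tau$-functions (\cite{Pal}), and through surgery on isoradial graphs in \cite{Dub_CR}. Lemma \ref{Lem:cross} is in the same spirit. The passage from $W$ to $F$ is Chelkak's notion of s-holomorphicity (\cite{Che}), whose regularity theory is developed in \cite{Che,CLR} by other means. The relation between signed area and Wirtinger's inequality is classical in convex geometry, and the construction of $\iota^\sharp$ is the Bloch wave method of periodic homogenization.

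\subsection{Open questions}

We have not computed the constants $\mc C(u)$ or the positions $z(u)$ in closed form. On isoradial graphs, $\mc C$ is the explicit constant of \cite{CIM}. Without periodicity, we do not know whether the logarithm in Theorem \ref{Thm:main} is necessary. It arises in \eqref{eq:cousin}, where each dyadic scale may shift the apparent position of a branch point by a bounded amount.

\end{document}
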